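\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\rc}{\mathsf{RC}_{\mathrm{LD}}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\crt}{\mathrm{cr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\SRP}{\mathrm{SRP}}
\newcommand{\I}{\mathrm{I3}}
\newcommand{\dm}[1]{\langle #1\rangle}

\begin{document}

\title{A reflection calculus for set theory and its omega-rule interpretation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reflection calculus is the strictly positive fragment of polymodal provability logic. We let the free left-distributive algebra act on its formulas, and add an axiom which makes the modalities behave like elementary embeddings. The resulting logic $\rc$ is defined by finite combinatorics from the Laver tables. We interpret its modalities as nested reflection rules and nested $\omega$-rules over a weak set theory.

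We prove that Beklemishev's reduction property holds for this interpretation and that, given a rank-into-rank embedding, the consistency ordering of $\rc$ is well-founded. It follows that every $\Pi^1_1$ theorem of $\ZFC$, even with $n$-subtle cardinals, can be proven by $\omega$-rules nested along this ordering. The method of provability algebras thus extends to full set theory.
\end{abstract}

\section{Introduction}

Provability logic began as a description of what a formal theory knows about its own proofs, and by Solovay's theorem \cite{Solovay} this description is complete. It became a tool for measuring theories when Beklemishev \cite{Bek04} applied Japaridze's polymodal logic $\mathsf{GLP}$ to Peano Arithmetic. His analysis rests on two facts. The closed formulas of $\mathsf{GLP}$, ordered by consistency, are well-founded of height $\varepsilon_0$. Moreover, they enjoy the \emph{reduction property}: each reflection principle is partially conservative over the finite iterations of the next weaker one. Only conjunctions and diamonds are needed for this, and the corresponding fragment is known as the \emph{reflection calculus} \cite{Bek12,Dashkov}.

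Fern\'andez-Duque and Joosten \cite{FDJ} interpreted transfinitely many modalities by nested $\omega$-rules, in the hope of carrying this method into second-order arithmetic. Predicative theories have since been treated in \cite{CFJL,BP}, and Fern\'andez-Duque \cite{FD} asked about stronger systems, including set theories. The strongest reflection calculus that we know of is the recent one of Pakhomov and Lazar \cite{PL}, which reaches bar induction and the Bachmann--Howard ordinal. By cut elimination, Arai has analyzed full second-order arithmetic \cite{Arai23}, and has bounded the provably countable ordinals of $\mathrm{ZF}$ non-effectively \cite{Arai11}.

We shall give a reflection calculus for $\ZFC$ and beyond. The characteristic axiom of the usual calculus lets a formula pass \emph{unchanged} under a stronger diamond. We index the diamonds by elements $k$ of the free left-distributive algebra, and also let an arbitrary formula pass under a diamond provided that it is \emph{moved by $k$}. The resulting logic $\rc$ carries a recursively enumerable consistency ordering $\prec$. Neither the logic nor the ordering makes any reference to sets or to proofs in set theory.

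To each formula $A$ with a distinguished point $t$ we attach set theories $T(A,t,n)$, for $1\le n\le\omega$, in which $\Sigma_n$ formulas about the universe may be reflected as prescribed by $A$. Let $\SRP$ be $\ZFC$ together with the axioms \emph{there is an $n$-subtle cardinal}, one for each $n$. Let $\I$ state that there is a non-trivial elementary embedding $V_\lambda\to V_\lambda$ with $\lambda$ a limit ordinal. We write $|U|$ for the supremum of the primitive recursive well-orders which a theory $U$ proves to be well-founded.

\begin{theorem}\label{main}
Assume $\I$.
\begin{enumerate}
\item The relation $\prec$ is well-founded, and its height $\Theta$ is a recursive ordinal.
\item For $t>0$, the theory $T(A,t,n+1)$ is $\Pi_n$-conservative over $T(A,t,n)$. If $u<t$ is a point of $A$, then $T(A,t,\omega)$ is conservative over $T(A,u,\omega)$.
\item If $\SRP$ proves that a primitive recursive tree is well-founded, then this is derivable in Zermelo set theory using $\omega$-rules of nesting depth less than $\Theta$.
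\item $|\ZFC|\le|\SRP|\le\Theta<|\ZFC+\I|$.
\end{enumerate}
\end{theorem}

The second item is the core of the paper, and the last two are derived from it. The fourth gives only an upper bound: we do not claim that $\Theta=|\SRP|$, nor that $\prec$ is linear.

Several ideas are borrowed. Our proof of the reduction property uses existentially closed models, in the manner of Avigad \cite{Avigad}. The well-foundedness proof adapts the usual realization of ultrapowers by countable completeness, as in work on the Mitchell order \cite{Steel}. Subtle cardinals are extracted from indiscernibles in the spirit of Friedman \cite{Friedman}, and the final appeal to G\"odel's theorem is in the style of Pakhomov and Walsh \cite{PW}. Carlson \cite{Carlson} proposed finite patterns of elementarity as a source of ordinal notations, and Qi \cite{Qi} used finite patterns of rank-into-rank embeddings to show that the unboundedness of the periods of Laver tables is unprovable in Peano Arithmetic.

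\paragraph{Plan of the paper} Section \ref{SecLogic} defines $\rc$, and Section \ref{SecSet} introduces our base set theory. Section \ref{SecNested} interprets the modalities as nested rules. Section \ref{SecWF} proves that the consistency ordering is well-founded, and Section \ref{SecRed} proves the reduction property. Section \ref{SecZF} applies these results to $\SRP$. Appendix \ref{App} discusses our hypotheses and what remains open.

\section{The logic $\rc$}\label{SecLogic}

The $n$th \emph{Laver table} is the unique operation on $\{1,\dots,2^n\}$ which satisfies the left-distributive law $x\cdot(y\cdot z)=(x\cdot y)\cdot(x\cdot z)$ together with $x\cdot 1\equiv x+1\pmod{2^n}$. Let $\mathbb A$ be the free left-distributive algebra on one generator $j$, and put $j_{[1]}=j$ and $j_{[i+1]}=j_{[i]}\cdot j$. For $k\in\mathbb A$, let $\crt(k)$ be the largest $n$ such that $k$ evaluates to $2^n$ in the $n$th table when $j$ is sent to $1$. For $p\in\mathbb N$, define
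\[k(p)=\crt(k\cdot j_{[2^p]}).\]

Given an elementary embedding $j:V_\lambda\to V_\lambda$ witnessing $\I$, we have $V_\lambda\models\ZFC$. The operation $k\cdot l=\bigcup_{\xi<\lambda}k(l\restriction V_\xi)$ on embeddings is left-distributive, so every $k\in\mathbb A$ names an embedding. We shall use the following result \cite{Laver}; see also \cite{Dehornoy,DJ}.

\begin{theorem}[Laver, Steel]\label{LS}
The critical points of these embeddings form an increasing sequence $\gamma_0<\gamma_1<\cdots$ of order type $\omega$. The critical point of $k$ is $\gamma_{\crt(k)}$, and $k(\gamma_p)=\gamma_{k(p)}$.
\end{theorem}

Consequently $\crt$ is total, the map $p\mapsto k(p)$ is strictly increasing with least moved point $\crt(k)$, and
\[\crt(k\cdot l)=k(\crt(l)),\qquad (k\cdot l)(k(p))=k(l(p)).\]
Let $\mathsf L$ be the arithmetical sentence which asserts these facts. We assume $\mathsf L$ throughout. The axiom $\I$ itself is only used in Section \ref{SecWF}.

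A \emph{level} is a pair $(p,m)$ of natural numbers. Levels are ordered lexicographically, and $k(p,m)=(k(p),m)$. Formulas are built from $\top$ and constants $\cc_p$, for $p\in\mathbb N$, using $\wedge$ and modalities $\dm{k,\alpha}$, where $k\in\mathbb A$ and $\alpha=(p,m)$ is a level with $m\ge1$. The algebra acts on formulas by fixing $\top$, commuting with $\wedge$, and setting
\[l\,\cc_p=\cc_{l(p)},\qquad l\,\dm{k,\alpha}A=\dm{l\cdot k,l\alpha}\,lA.\]
The \emph{height} of a formula is the level given by $|\top|=(0,0)$, $|\cc_p|=(p,0)$, $|A\wedge B|=\max(|A|,|B|)$ and
\[|\dm{k,\alpha}A|=\min\{\beta\ge\alpha: k\beta\ge|A|\}.\]

\begin{definition}
The logic $\rc$ is given by the following axioms and rules:
\begin{enumerate}
\item $A\vdash A$, $A\vdash\top$, $A\wedge B\vdash A$ and $A\wedge B\vdash B$, together with cut and the introduction of $\wedge$ on the right;
\item from $A\vdash B$ infer $\dm{k,\alpha}A\vdash\dm{k,\alpha}B$;
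\item $\dm{k,(p,m)}A\vdash\cc_p$;
\item $\cc_q\wedge\dm{k,\alpha}A\vdash\dm{k,(q,r)}A$, for $(q,r)\le\alpha$;
\item $C\wedge\dm{k,\alpha}A\vdash\dm{k,\alpha}(A\wedge C)$, for $|C|<\alpha$;
\item $C\wedge\dm{k,\alpha}A\vdash\dm{k,\alpha}(A\wedge kC)$.
\end{enumerate}
\end{definition}

Axioms 4 and 5 are the familiar principles of the reflection calculus. One may think of $\dm{k,\alpha}A$ as asserting that there is an extender of strength $\alpha$ whose ultrapower contains $A$. Axiom 5 then expresses strength, and Axiom 6 elementarity.

The \emph{points} of $A$ are the elements of $\pt(A)=\{p:A\vdash\cc_p\}$. By induction on derivations, these are exactly the numbers $p$ such that $\cc_p$ or some $\dm{k,(p,m)}$ occurs in $A$ outside the scope of all modalities. In particular $\pt(A)$ is finite and $\pt(lA)=l[\pt(A)]$.

\begin{lemma}\label{equiv}
We have $|lA|\le l|A|$. If $A\vdash B$, then $lA\vdash lB$.
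\end{lemma}

\begin{proof}
The first claim is an induction on $A$, using that $k\beta\ge|B|$ implies $(l\cdot k)(l\beta)=l(k\beta)\ge l|B|$. It shows that $l$ preserves Axiom 5. Axiom 6 is preserved because $l(kC)=(l\cdot k)(lC)$, and the other cases are immediate.
\end{proof}

\begin{definition}
A \emph{pointed formula} is a pair $(A,t)$ with $t\in\pt(A)$. We write $(B,u)\prec(A,t)$ if, for some $r\ge0$,
\[A\vdash\dm{k_1,\alpha_1}\cdots\dm{k_r,\alpha_r}B\qquad\text{and}\qquad u<k_r(\cdots k_1(t)\cdots).\]
\end{definition}

This relation is transitive and recursively enumerable. When it is well-founded, we denote by $\Theta$ the least ordinal greater than all of its ranks.

It will be convenient to work with diamonds which keep track of all points. A \emph{move from $A$} is a triple $(k,\alpha,B)$, with $\alpha=(s,r)$, such that $A\vdash\dm{k,\alpha}B$ and
\[\pt(B)\supseteq k[\pt(A)]\cup\{p\in\pt(A):p\le s\}.\]
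After a move, $k(p)$ is the new name of the old point $p$, and for $p\le s$ the old name denotes a \emph{copy} of it. Axioms 4--6 give the following at once.

\begin{lemma}[Refinement]\label{refine}
Suppose that $A\vdash\dm{k,\alpha}B$ with $\alpha=(s,r)$, and that $A\vdash C$ with $|C|<\alpha$. Let
\[B'=B\wedge C\wedge kA\wedge\textstyle\bigwedge\{\cc_p:p\in\pt(A),\ p\le s\}.\]
Then $(k,(s',r'),B')$ is a move from $A$ whenever $s'\in\pt(A)$, $r'\ge1$ and $(s',r')\le\alpha$.
\end{lemma}

\section{Weak set theory}\label{SecSet}

Our base theory $\B$ has the language $\{\in\}$, and its only axioms are extensionality and $\Delta_0$-separation. In particular, it does not include foundation. We use the L\'evy classes $\Sigma_r$ and $\Pi_r$ up to logical equivalence, with $\Sigma_0=\Pi_0=\Delta_0$, and write $\phi^a$ for the relativization of $\phi$ to $a$.

Let $\Nat(z)$ be the usual $\Delta_0$ definition of the finite ordinals. For $x\in\mathbb N$, the formula
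\[\nu_x(z)\ :=\ \bigwedge_{i<x}\exists y\in z\,\nu_i(y)\ \wedge\ \forall y\in z\bigvee_{i<x}\nu_i(y)\]
says that $z$ is the $x$th of them.

Given $N\models\B$, we form $N^+$ by adding one new element for each parametrically definable subset of $N$ which is not yet the extension of an element. Thus $N$ itself is represented by a transitive element of $N^+$.

\begin{lemma}\label{plus}
Let $N\models\B$.
\begin{enumerate}
\item $N^+\models\B$.
\item If $a$ is a transitive element of $M\models\B$ and $N$ is an elementary substructure of $a$, then the inclusion extends to a $\Delta_0$-elementary embedding $N^+\to M$ which sends $N$ to $a$.
\item If $\psi\in\Sigma_1$, $\vec b\in N$ and $N^+\models\psi(\vec b,N)$, then there is a formula $\sigma$ such that $N\models\sigma(\vec b)$ and
\[\B\vdash a\text{ is transitive}\wedge\vec x\in a\wedge\sigma^a(\vec x)\to\psi(\vec x,a).\]
\end{enumerate}
\end{lemma}

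\begin{proof}
Let $\chi(\vec X)$ be bounded and let formulas $\phi_i(z,\vec y)$ be given. There is a formula $\chi^*(\vec y)$ such that, provably from extensionality, $\chi(\vec X)\leftrightarrow(\chi^*)^a(\vec y)$ whenever $a$ is transitive, $\vec y\in a$ and $X_i=\{z\in a:\phi_i^a(z,\vec y)\}$. Indeed, translate $X_1=X_2$ as $\forall z\,(\phi_1(z)\leftrightarrow\phi_2(z))$, translate $X_1\in X_2$ as $\exists z\,(\phi_2(z)\wedge\forall w\,(w\in z\leftrightarrow\phi_1(w)))$, and let bounded quantifiers range over $a$.

Every element of $N^+$ is a definable subset of $N$, so the translation gives the first item. For the second, send a definable subset of $N$ to the subset of $a$ with the same definition. For the third, translate the matrix of $\psi$ using definitions of the witnesses, and quantify the parameters of these definitions existentially.
\end{proof}

\section{Nested reflection rules}\label{SecNested}

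From now on, the formulas $A$ to which we attach theories have $0$ as a point. The language $\mathcal L(A,t)$ has $\in$ and a constant $a_p$ for each point $p<t$ of $A$. We let $a_t$ stand for the universe, so that $x\in a_t$ is true and $\phi^{a_t}$ is $\phi$. If $\alpha=(s,r)$ and $s\le t$ is a point, an \emph{$\alpha$-formula} is a $\Sigma_r$ formula $\psi$ of $\mathcal L(A,s)$. It will be used in the form $\psi^{a_s}$.

Let $(k,\alpha,B)$ be a move from $A$, and let $\phi$ be a formula of $\mathcal L(B,k(t))$. We obtain a formula $\Diamond_k\phi$ of $\mathcal L(A,t)$ by simultaneously replacing $a_{k(p)}$ by $a_p$, for each point $p<t$ of $A$, and replacing every other constant by a new, existentially quantified variable.

\begin{definition}\label{theories}
For $n\ge1$, the theories $T(A,t,n)$ are the least deductively closed sets of $\mathcal L(A,t)$-sentences which contain the following axioms. We write $T(A,t,\omega)$ for $\bigcup_nT(A,t,n)$.

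\smallskip\noindent{\bf Base axioms.} These are $\B$, the statements that each constant $a_p$ is a non-empty transitive model of $\B$, and $a_p\in a_q$ for $p<q<t$.

\smallskip\noindent{\bf Reflection axioms.} Let $(k,\alpha,B)$ be a move from $A$ with $\crt(k)>0$ and $\alpha=(s,r)\le(t,n)$. Let $d\le\min(s,\crt(k))$ be a point of $A$, let $\psi(\vec x)$ be an $\alpha$-formula, and let $\theta\in T(B,k(t),n)$. Then we have the axiom
\[\forall\vec x\in a_d\,\Big(\psi^{a_s}(\vec x)\to\Diamond_k\big(\theta\wedge\vec x\in a_s\wedge\psi^{a_s}(\vec x)\big)\Big).\]

\smallskip\noindent{\bf Omega axioms.} Let $(k,\alpha,B)$ be a move from $A$ with $\crt(k)=0$ and $\alpha=(s,r)\le(t,n)$. Let $t'$ be a point of $B$ with $s\le t'<k(0)$, let $\psi(z)$ be an $\alpha$-formula, and let $\theta\in T(B,t',\omega)$. If for every $x\in\mathbb N$ the sentence $\theta$ logically implies $\forall z\in a_0\,(\nu_x(z)\to\neg\psi^{a_s}(z))$, then we have the axiom
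\[\forall z\in a_0\,\big(\Nat(z)\to\neg\psi^{a_s}(z)\big).\]
\end{definition}

The formula under $\Diamond_k$ is read in $\mathcal L(B,k(t))$, where it speaks about the copies. For example, take $\alpha=(t,r)$ and $d=\crt(k)$. If $d=t$, the reflection axioms say that every true $\Sigma_r$ formula holds in some transitive set, with $\theta$ as a side condition. If $k(d)=t$, they imply that $a_d$ is a $\Sigma_r$-elementary substructure of the universe. The omega axioms apply an $\omega$-rule to a single sentence $\theta$, which may itself have been obtained by $\omega$-rules.

We stratify the definition by nesting depth. Let $T_0(A,t,n)$ consist of the consequences of the base axioms, and define $T_{\rho+1}$ as above but with the side formulas $\theta$ taken from the theories $T_\rho$. Then $T$ is the increasing union of the $T_\rho$, for $\rho<\omega$.

\begin{lemma}\label{basic}\
\begin{enumerate}
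\item {\rm (Monotonicity)} If $A\vdash A'$ and $n'\le n$, then $T_\rho(A',t,n')\subseteq T_\rho(A,t,n)$.
\item {\rm (Shift)} If $\crt(l)>0$, then renaming each $a_p$ as $a_{l(p)}$ sends $T_\rho(A,t,n)$ into $T_\rho(lA,l(t),n)$.
\item {\rm (Restriction)} If $u<t$ are points of $A$ and $\phi\in T_\rho(A,u,n')$, then $\phi^{a_u}\in T_\rho(A,t,n)$, for any $n$ and $n'$.
\item {\rm (Locality)} If $n<\omega$ and $\phi\in T_\rho(A,t,n)$, then $\phi\in T_\rho(A',t,n)$ for some $A'$ such that $A\vdash A'$, $|A'|\le(t,n)$ and $\pt(A')=\pt(A)\cap[0,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each item is proven by induction on $\rho$. It suffices to consider axioms, taking conjunctions of the formulas $A'$ in the last item. Base axioms present no difficulty.

\paragraph{1} Lemma \ref{refine} turns a move $(k,\alpha,B)$ from $A'$ into a move $(k,\alpha,B')$ from $A$ with $B'\vdash B$. By the induction hypothesis, $\theta$ remains available. The new axiom implies the old one, since at most it replaces some existentially quantified variables by constants.

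\paragraph{2} Apply $l$ to all data. By Lemma \ref{equiv} and $\mathsf L$, the triple $(l\cdot k,l\alpha,lB)$ is a move from $lA$. The side conditions are preserved because $l$ is increasing and fixes $0$.

\paragraph{3} Use the same move, whose level is at most $(u,n')<(t,n)$. For an omega axiom, keep $\theta$. For a reflection axiom, replace $\theta$ by $\theta^{a_{k(u)}}$, which lies in the required theory by the induction hypothesis. Conjoin base axioms stating that the lower constants are transitive elements of the transitive set $a_{k(u)}$. Since $\Diamond_k$ identifies $a_{k(u)}$ with $a_u$, the resulting axiom implies the relativization of the old one.

\paragraph{4} For a reflection axiom, apply the induction hypothesis to $\theta$. It gives $B'$ with $B\vdash B'$, $|B'|\le k(t,n)$ and $\pt(B')=\pt(B)\cap[0,k(t)]$. Put
\[A'=\dm{k,\alpha}B'\wedge\textstyle\bigwedge\{\cc_p:p\in\pt(A),\ p\le t\}.\]
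Then $|A'|\le(t,n)$, and $(k,\alpha,B')$ is a move from $A'$ which yields the same axiom. For an omega axiom, the induction hypothesis gives a formula of height at most $(t',n')<(k(0),0)$, for some $n'$. Let $B'$ be its conjunction with the constants $\cc_{k(p)}$, for the points $p\le t$ of $A$, and define $A'$ in the same way.
\end{proof}

\section{Well-foundedness}\label{SecWF}

In this section we fix an embedding $j$ as in Theorem \ref{LS}. We shall assign to each formula $A$ a set $\|A\|\in V_\lambda$ in such a way that derivability implies definability.

For $\alpha=(p,m)$ put $\hat\alpha=\gamma_p+\omega\cdot m$, so that $k(\hat\alpha)=\widehat{k\alpha}$. Let $\|\top\|=\varnothing$, $\|\cc_p\|=\gamma_p$ and $\|A\wedge B\|=(\|A\|,\|B\|)$. Finally, let $\|\dm{k,\alpha}B\|=(\gamma_p,\eta,E)$, where $\eta$ is least such that $\|B\|\in k(V_\eta)$ and
\[E=\big\{(a,X): a\in V_{\hat\alpha},\ X\subseteq V_{\hat\alpha}\times V_\eta,\ (a,\|B\|)\in k(X)\big\}.\]
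By elementarity, for every formula $\phi$, all $z\in V_\lambda$ and all $a\in V_{\hat\alpha}$,
\begin{equation}\label{los}
V_\lambda\models\phi(k(z),a,\|B\|)\iff\big(a,\{(v,w)\in V_{\hat\alpha}\times V_\eta:V_\lambda\models\phi(z,v,w)\}\big)\in E.
\end{equation}

\begin{lemma}\label{sound}\
\begin{enumerate}
\item $\|lA\|=l(\|A\|)$.
\item If $|A|=\beta$, then $\|A\|\in V_{\hat\beta+\omega}$.
\item If $A\vdash B$, then $\|B\|$ is definable in $(V_\lambda,\in)$ from the single parameter $\|A\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two items are inductions on $A$. For the first, note that $\|\dm{k,\alpha}B\|$ is defined from $\gamma_p$, $\|B\|$ and $k\restriction V_\xi$ for any large enough $\xi<\lambda$, and that $l(k\restriction V_\xi)=(l\cdot k)\restriction V_{l(\xi)}$. For the second, if $|\dm{k,\alpha}B|=\beta$ then $\|B\|\in V_{k(\hat\beta)+\omega}$, so that $\eta<\hat\beta+\omega$; moreover $\hat\alpha\le\hat\beta$.

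The third item is an induction on derivations, in which items 1 and 3 of the calculus are trivial. In each remaining case the left side contains some $\dm{k,\alpha}B$, and the right side has the form $\dm{k,\alpha'}B'$, where $\alpha'\le\alpha$ and the point of $\alpha'$ occurs on the left. Furthermore, $\|B'\|$ is definable from $k(z)$, $a$ and $\|B\|$, for some $z$ and some $a\in V_{\hat\alpha}$ which are definable from the left side. For Rule 2 this is the induction hypothesis. For Axiom 5 take $a=\|C\|$, which lies in $V_{\hat\alpha}$ by the second item. For Axiom 6 take $z=\|C\|$ and use the first item.

Since $\hat\alpha$ is a limit ordinal, $V_{\hat\alpha}$ is closed under pairs. Hence \eqref{los} expresses the conditions $\|B'\|\in k(V_{\eta'})$ and $(a',\|B'\|)\in k(X)$, uniformly in $\eta'$, $X$ and $a'\in V_{\hat\alpha}$, in terms of the left side. These conditions define $\|\dm{k,\alpha'}B'\|$.
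\end{proof}

\begin{theorem}\label{wf}
If $\I$ holds, then $\prec$ is well-founded.
\end{theorem}

\begin{proof}
For any formula $A$ and any $t\in\mathbb N$, let $o(A,t)$ be the least ordinal $\xi$ such that, for some $y$, the pair $(y,\xi)$ has the same complete type in $(V_\lambda,\in)$ as $(\|A\|,\gamma_t)$. We claim that
\begin{enumerate}
\item if $A\vdash B$, then $o(B,t)\le o(A,t)$;
\item if $u\in\pt(B)$ and $u<t$, then $o(B,u)<o(B,t)$;
\item $o(B,k(t))\le o(\dm{k,\alpha}B,t)$.
\end{enumerate}
The first two claims follow from Lemma \ref{sound}.3, by applying the relevant definition to $y$ in place of the original parameter.

For the third, consider $\mu=\{Y\subseteq V_\eta:\|B\|\in k(Y)\}$. This is a countably complete ultrafilter, definable from $\|\dm{k,\alpha}B\|$. A formula $\phi$ holds of $(\|B\|,\gamma_{k(t)})$ if and only if $\{w\in V_\eta:\phi(w,\gamma_t)\}\in\mu$. Let $(y,\xi)$ realize the type of $(\|\dm{k,\alpha}B\|,\gamma_t)$, and define $\eta'$ and $\mu'$ from $y$ in the same way. Then $\mu'$ is a countably complete ultrafilter, and it contains $\{w\in V_{\eta'}:\phi(w,\xi)\}$ for each $\phi$ in the type of $(\|B\|,\gamma_{k(t)})$. If $w$ belongs to all of these sets, then $(w,\xi)$ realizes that type.

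Together, the three claims show that $(B,u)\prec(A,t)$ implies $o(B,u)<o(A,t)$.
\end{proof}

\section{Reduction}\label{SecRed}

Call $(A,t)$ \emph{conservative} if, for every point $u<t$ of $A$ and every sentence $\phi$ of $\mathcal L(A,u)$,
\[\phi^{a_u}\in T(A,t,\omega)\ \Longrightarrow\ \phi\in T(A,u,\omega).\]
By compactness, every countable model of $T(A,u,\omega)$ is then an elementary substructure of $a_u$ in some countable model of $T(A,t,\omega)$. Our goal in this section is the following.

\begin{theorem}[Reduction]\label{reduction}\
\begin{enumerate}
\item For $t>0$ and $1\le n<\omega$, the theory $T(A,t,n+1)$ is $\Pi_n$-conservative over $T(A,t,n)$.
\item If $\prec$ is well-founded, then every $(A,t)$ is conservative.
\end{enumerate}
\end{theorem}

Both items will come from one construction. We build a chain of models in whose union every true formula of the top level is implied by a true formula of lower level. This implication uses only a consequence of $A$ of small height. Axiom 5 lets us pass that consequence under a diamond, so the implication also holds in the copy.

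\subsection{Stages}

Fix $n$ with $0\le n<\omega$. We consider pointed formulas $(A,t)$ with $t>0$, and in this subsection and the next $u$ denotes the largest point of $A$ below $t$.

\begin{definition}
A \emph{stage} is a triple $(A,t,M)$, where $M$ is a countable $\mathcal L(A,t)$-structure of the following kind.
\begin{itemize}
\item If $n\ge1$, then $M\models T(A,t,n)$.
\item If $n=0$, then $M=N^+$ for some $N\models T(A,u,\omega)$, and $a_u$ denotes $N$.
\end{itemize}
A level $(s,r)$ is \emph{low} if $s\in\pt(A)$, $r\ge1$ and $(s,r)<(t,n+1)$. We write $M\le M'$ if $M$ is an $\in$-substructure of $M'$ and every $\Sigma_n$ formula with parameters which is true in $M$ is true in $M'$.
\end{definition}

By Lemmas \ref{plus}.1 and \ref{basic}.3, every stage has the following properties.
\begin{enumerate}
\item[(S1)] $M$ satisfies the base axioms and all omega axioms of low level.
\item[(S2)] For every point $s<t$, the set $a_s$ is a model of $T(A,s,\omega)$ in $M$.
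\end{enumerate}

\begin{lemma}[Extension]\label{ext}
Let $(A,t,M)$ be a stage. If $n=0$, assume that all pointed formulas below $(A,t)$ are conservative. Let $(k,\alpha,B)$ be a move from $A$ with $\crt(k)>0$ and $\alpha=(s,r)$ low. Let $d\le\min(s,\crt(k))$ be a point of $A$, let $\sigma$ be an $\alpha$-formula, and suppose that $M\models\vec b\in a_d\wedge\sigma^{a_s}(\vec b)$.

Then there is a stage $(B,k(t),M')$ such that $M\le M'$, $a_{k(p)}^{M'}=a_p^M$ for all points $p<t$ of $A$, and $M'\models\vec b\in a_s\wedge\sigma^{a_s}(\vec b)$.
\end{lemma}

\begin{proof}
Suppose that $n\ge1$. Take the elementary diagram of $(M,\in)$, the theory $T(B,k(t),n)$, the required identifications of constants, and $\vec b\in a_s\wedge\sigma^{a_s}(\vec b)$. By the reflection axioms, every finite part of this set can be satisfied in $M$. Let $M'$ be a countable model of it.

Suppose that $n=0$ and $M=N^+$. Then $s\le u$, and the same argument gives an elementary extension $N_1$ of $N$ which satisfies $T(B,k(u),\omega)$, with the required identifications and the required copy. Let $u'$ be the largest point of $B$ below $k(t)$. Then $k(u)\le u'$ and $(B,u')\prec(A,t)$. By conservativity, there is a countable $N'\models T(B,u',\omega)$ in which $N_1$ is an elementary substructure of $a_{k(u)}$; if $k(u)=u'$, we simply take $N'=N_1$. Put $M'=(N')^+$ and apply Lemma \ref{plus}.2.
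\end{proof}

\begin{definition}
Let $(A,t,M)$ be a stage, let $\psi$ be an $\alpha$-formula with $\alpha=(s,r)\le(t,n+1)$, and let $\vec b\in M$. A \emph{certificate} for $\psi(\vec b)$ consists of a low level $\alpha'=(s',r')\le\alpha$, an $\alpha'$-formula $\sigma$ and a formula $C$ of $\rc$ such that
\begin{enumerate}
\item $A\vdash C$ and $|C|<\alpha$;
\item $M\models\vec b\in a_{s'}\wedge\sigma^{a_{s'}}(\vec b)$;
\item the sentence $\eta:=\forall\vec x\in a_{s'}\,(\sigma^{a_{s'}}(\vec x)\to\psi(\vec x))$ belongs to $T(C,s,\omega)$.
\end{enumerate}
\end{definition}

\subsection{The chain construction}

\begin{proposition}\label{step}
Let $(A,t,M)$ be a stage. If $n=0$, assume that all pointed formulas below $(A,t)$ are conservative. Then there is a model $M_\infty$ of $T(A,t,n+1)$ such that $M\le M_\infty$ and the constants have the same values in both.
\end{proposition}

\begin{proof}
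We build stages $(A_i,t_i,M_i)$, starting from the given one, with $M_i\le M_{i+1}$. At each step we either keep $A_i$, $t_i$ and the constants, or apply Lemma \ref{ext} to a move $(k,\alpha,A_{i+1})$ from $A_i$ such that $A_{i+1}\vdash kA_i$. Anything below $(A_i,t_i)$ is then below $(A,t)$, so the hypothesis of that lemma is always met.

For $i\le i'$, let $f$ be the composition of the embeddings used between the two stages. Then $A_{i'}\vdash fA_i$ and $t_{i'}=f(t_i)$, and $a_{f(p)}$ has at stage $i'$ the value which $a_p$ had at stage $i$. By Lemmas \ref{equiv} and \ref{basic}, applying $f$ carries derivable diamonds, members of the theories $T_\rho$, and certificates from stage $i$ to stage $i'$. Whenever we use data from an earlier stage, we tacitly apply $f$ to them.

We attend infinitely often to each of the following countably many tasks.

\smallskip\noindent\emph{Tasks of the first kind.} Such a task is a $\Pi_n$ formula $\chi$ with parameters from some stage. If the current stage $(A_i,t_i,M_i)$ has an extension $(A_i,t_i,M')$, with $M_i\le M'$ and the same constants, in which $\chi$ fails, we pass to it. Otherwise we do nothing.

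\smallskip\noindent\emph{Tasks of the second kind.} Such a task consists of data $(k,\alpha,B)$, $d$, $\psi$ for a reflection axiom of level $\alpha=(s,r)\le(t_i,n+1)$, together with a tuple $\vec b\in a_d$. Suppose that there is a certificate $(\alpha',\sigma,C)$ for $\psi(\vec b)$ at the current stage. Form the move $(k,\alpha',B')$ of Lemma \ref{refine}, and apply Lemma \ref{ext} to it, with $\sigma$, $\vec b$ and the point $\min(d,s')$. If there is no certificate, do the same with $\alpha'=(0,1)$, $C=\top$, a trivially true $\sigma$ and no parameters. In both cases, $B'\vdash B$ and $B'$ has all the current points $p\le s$ among its points.

\smallskip
Let $M_\infty$ be the union of the chain. The inclusions are $\Delta_0$-elementary, and $\Sigma_{n-1}$-elementary when $n\ge1$. Hence $M_i\le M_\infty$, and a $\Sigma_n$ formula true in $M_\infty$ is true in all sufficiently late $M_i$.

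\paragraph{Claim.} \emph{Let $\psi$ be an $\alpha$-formula, with $\alpha=(s,r)\le(t,n+1)$, and suppose that $M_\infty\models\vec b\in a_s\wedge\psi^{a_s}(\vec b)$. If $n=0$, suppose also that $\vec b\in a_u$ at some stage. Then $\psi(\vec b)$ has a certificate at all sufficiently late stages.}

\smallskip
If $\alpha$ is low, then $\psi^{a_s}(\vec b)$ holds at all late stages. Take $\alpha'=\alpha$ and $\sigma=\psi$, and let $C$ be the conjunction of the $\cc_p$ for the points $p\le s$.

Otherwise $\alpha=(t,n+1)$ and $\psi=\exists\vec y\,\chi$ with $\chi\in\Pi_n$. Choose $\vec e$ such that $M_\infty\models\chi(\vec b,\vec e)$.

Let $n\ge1$, and consider a stage $i$ at which we attended to $\chi(\vec b,\vec e)$. We cannot have falsified this formula, since its negation would persist to $M_\infty$. So $T(A_i,t_i,n)$ and the $\Sigma_n$ diagram of $M_i$ together prove $\chi(\vec b,\vec e)$. By compactness there is a $\Sigma_n$ formula $\sigma$ with $M_i\models\sigma(\vec b)$ and $\forall\vec x\,(\sigma\to\psi)\in T(A_i,t_i,n)$. Locality provides $C$, of height at most $(t_i,n)$, and we take $\alpha'=(t_i,n)$.

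Let $n=0$, and consider a stage at which $\vec b\in a_u$ and $\vec e$ is present. Lemma \ref{plus}.3, with the lower constants among the parameters, gives a formula $\sigma$ of some level $(u,r')$ such that $\eta$ follows from the base axioms. Let $C$ be the conjunction of the $\cc_p$ for the points $p\le t$. This proves the claim.

\paragraph{Verification.} We show by induction on $\rho$, for all $i$ at once, that $M_\infty$ with the constants of stage $i$ satisfies $T_\rho(A_i,t_i,n+1)$. The case $i=0$ then gives the proposition. Base axioms are $\Pi_2$, so they hold in the union of the chain.

Consider a reflection axiom with side formula $\theta$, and let $\vec b\in a_d$ satisfy $\psi^{a_s}$ in $M_\infty$. Each time that we attend to the corresponding task, we reach a stage $(B',k(t),M')$ with $B'\vdash B$. By Monotonicity and the induction hypothesis, $\theta$ holds in $M_\infty$ with the constants of that stage. These constants also satisfy the identifications made by $\Diamond_k$. It remains to find one such occasion on which
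\begin{equation}\label{copy}
M_\infty\models\vec b\in a_s\wedge\psi^{a_s}(\vec b)
\end{equation}
holds for the new constants. Here $\psi$ and $s$ are not shifted by $k$, as they are to refer to the copies.

If $s=k(t)$, then $s=t$ and $k$ fixes all points up to $t$, so \eqref{copy} repeats our assumption. Assume then that $s<k(t)$.

When $n=0$, we first check that $\vec b\in a_u$ at some stage. This is clear if $d<t$. If $d=t$, then $s=t=\crt(k)$, so $k(u)=u$. The elements of $\vec b$ are definable subsets of $a_u$. After we have attended to the task, $t$ is a point with $u<t<k(t)$, and it names a transitive model of $\B$ which contains $a_u$. By separation and extensionality, this model contains $\vec b$. Hence so does the largest constant of the new stage.

By the claim, we therefore attend to the task at some stage with a certificate $(\alpha',\sigma,C)$. The next stage $(B',k(t),M')$ satisfies $\vec b\in a_{s'}\wedge\sigma^{a_{s'}}(\vec b)$. Since $B'\vdash C$ and $s<k(t)$, Monotonicity and (S2) give $M'\models\eta^{a_s}$. Thus $M'\models\vec b\in a_s\wedge\psi^{a_s}(\vec b)$. This formula is bounded, so \eqref{copy} follows.

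Finally, consider an omega axiom with data $(k,\alpha,B)$, $t'$, $\psi$, $\theta$. Suppose that it fails in $M_\infty$, as witnessed by $b\in a_0$. By the claim, there is a certificate $(\alpha',\sigma,C)$ for $\psi(b)$ at some stage. Form the move $(k,\alpha',B')$ of Lemma \ref{refine}. Since $s\le t'$ and $B'\vdash B\wedge C$, both $\theta$ and $\eta^{a_s}$ belong to $T(B',t',\omega)$. Let $\theta'$ be their conjunction with base axioms which ensure that $a_0\subseteq a_{s'}$ and that $a_{s'}$ and $a_s$ are transitive. For every $x$, the sentence $\theta'$ logically implies $\forall z\in a_0\,(\nu_x(z)\to\neg\sigma^{a_{s'}}(z))$. Hence
\[\forall z\in a_0\,\big(\Nat(z)\to\neg\sigma^{a_{s'}}(z)\big)\]
is an omega axiom of low level. By (S1) it holds at this stage, which contradicts $\Nat(b)\wedge\sigma^{a_{s'}}(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
If a $\Sigma_n$ sentence is consistent with $T(A,t,n)$, then by Proposition \ref{step} it is consistent with $T(A,t,n+1)$. This is the first item.

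For the second, use induction along $\prec$; there is nothing to prove if $t=0$. Let $u$ be the largest point below $t$, and suppose that $\phi\notin T(A,u,\omega)$. Take a countable $N\models T(A,u,\omega)+\neg\phi$. Applying Proposition \ref{step} with $n=0$ to $N^+$, we obtain a model of $T(A,t,1)+\neg\phi^{a_u}$. As $\phi^{a_u}$ is bounded, the first item shows that it belongs to no $T(A,t,n)$. Smaller points are handled by the induction hypothesis for $(A,u)\prec(A,t)$.
\end{proof}

\section{The omega-rule and set theory}\label{SecZF}

In this section we assume only $\mathsf L$ and that $\prec$ is well-founded. As in \cite{FDJ}, we measure $\omega$-proofs by their nesting depth. For an ordinal $\xi$, let $\B_\xi$ be the deductive closure of $\B$ together with all sentences $\forall z\,(\Nat(z)\to\chi(z))$ such that, for some $\zeta<\xi$, we have $\forall z\,(\nu_x(z)\to\chi(z))\in\B_\zeta$ for every $x\in\mathbb N$. All of these theories are true in $V_{\omega+\omega}$.

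\begin{lemma}\label{omega}
Let $\xi$ be the rank of $(A,0)$. If $\phi^{a_0}\in T(A,t,\omega)$, then $\phi\in\B_\xi$.
\end{lemma}

\begin{proof}
By Theorem \ref{reduction} we may assume that $t=0$. We show that $T_\rho(A,0,n)\subseteq\B_\xi$ whenever $(A,0)$ has rank at most $\xi$, by induction on $\xi$ with a subsidiary induction on $\rho$.

A reflection axiom of $T_\rho(A,0,n)$ follows logically from its side formula $\theta\in T_{\rho-1}(B,0,n)$. Since $k(0)=0$, everything below $(B,0)$ is below $(A,0)$, so the subsidiary hypothesis applies.

For an omega axiom we have $s=0$, and its premises are relativizations to $a_0$ which belong to $T(B,t',\omega)$. By Theorem \ref{reduction}, the unrelativized premises belong to $T(B,0,\omega)$. Now $0<k(0)$, so $(B,0)$ has some rank $\zeta<\xi$. All premises thus lie in $\B_\zeta$, and the conclusion lies in $\B_\xi$.
\end{proof}

Next we write down formulas whose theories produce indiscernibles.

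\begin{lemma}\label{indisc}
Let $\Phi$ be a set of $\in$-sentences which is consistent with $\B_\xi$ for every $\xi<\Theta$. Then there is a structure with elements $K_0\in K_1\in\cdots$ such that
\begin{enumerate}
\item each $K_i$ is a transitive model of $\B$, and $K_0\models\Phi$;
\item if $z\in K_0$ and $\Nat(z)$, then every set containing $z$ has an $\in$-minimal element;
\item for $1\le i\le q$, $\vec x\in K_i$ and bounded $\phi$,
\[\phi(\vec x,K_i,\dots,K_q)\leftrightarrow\phi(\vec x,K_{i+1},\dots,K_{q+1}).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa_0=0$, $\kappa_{i+1}=j(\kappa_i)$, $j_0=j$ and $j_{i+1}=j\cdot j_i$. By $\mathsf L$ we have $\crt(j_i)=\kappa_i$, and $j_i(\kappa_q)=\kappa_{q+1}$ for $q\ge i$. Put also $l_0=j$ and $l_N=j_N\cdot l_{N-1}$. Then $\crt(l_N)=0$ and $l_N(0)=\kappa_{N+1}$. Define
\[A_N=\bigwedge_{i\le N}\cc_{\kappa_i}\ \wedge\ \dm{l_N,(\kappa_N,1)}\top\ \wedge\bigwedge_{1\le i<N}\dm{j_i,(\kappa_N,1)}\top.\]
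Each of these diamonds gives a move, by Lemma \ref{refine}. By Lemma \ref{omega}, the theory $T(A_N,\kappa_N,\omega)$ has a model in which $a_0\models\Phi$. In this model, let $K_i=a_{\kappa_i}$ for $i<N$.

The first condition holds by the base axioms. For the second, let $\psi(z)$ be the $\Sigma_1$ formula
\[\exists X\,\big(z\in X\wedge\forall y\in X\,\exists y'\in X\ y'\in y\big).\]
By induction on $x$, the formula $\nu_x(z)\to\neg\psi(z)$ is logically valid. So the second condition is an omega axiom, for the move given by $l_N$ and for $t'=\kappa_N$.

For the third condition, use the move given by $j_i$, with $d=\kappa_i$, the formula $\phi(\vec x,K_{i+1},\dots,K_{N-1})$, and enough base axioms as $\theta$. Here $\Diamond_{j_i}$ replaces $a_{\kappa_{q+1}}$ by $a_{\kappa_q}$ for $i\le q<N$. We therefore obtain $\phi(\vec x,K_i,\dots,K_{N-2})$, relativized to $K_{N-1}$, and the relativization can be dropped because $\phi$ is bounded. The converse follows by considering $\neg\phi$.

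Every finite set of our requirements is thus satisfiable, and we conclude by compactness.
\end{proof}

Recall that a regular cardinal $\kappa$ is \emph{$n$-subtle} if, for every club $D\subseteq\kappa$ and every family $S_v\subseteq\min v$ indexed by $v\in[\kappa]^n$, there is $H\subseteq D$ of size $n+1$ such that $S_v=S_w\cap\min v$ for all $v,w\in[H]^n$ with $\min v\le\min w$. For a primitive recursive tree $Q$, let $\WF(Q)$ say that $Q$ has no infinite branch. Let $\mathrm Z$ be Zermelo set theory with foundation.

\begin{proposition}\label{model}
If $\mathrm Z+\neg\WF(Q)$ is consistent with $\B_\xi$ for every $\xi<\Theta$, then $\SRP+\neg\WF(Q)$ is consistent.
\end{proposition}

\begin{proof}
Apply Lemma \ref{indisc} with $\Phi=\mathrm Z+\neg\WF(Q)$, and let $U$ be the transitive substructure $\bigcup_iK_i$. Below, indices are at least $1$ unless $K_0$ is mentioned explicitly.

Applying the third condition to formulas of the form $\psi^{K_i}(\vec x)$, we see that $K_i$ is an elementary substructure of $K_{i+1}$, and hence of $U$. By relativizing to a larger $K_q$, the third condition then extends to all formulas of $U$. Any increasing tuple of indices which are at least $i$ arises from $(i,i+1,\dots)$ by shifting final segments. Therefore:
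\begin{equation}\label{ind}
\text{$K_i,K_{i+1},\dots$ are order indiscernibles in $U$ over parameters from $K_i$.}
\end{equation}

The structure $U$ satisfies full separation. Indeed, a subset defined with parameters from $K_i$ may be defined in $K_i$, and so it is an element of $K_{i+1}$. Pairing, union, collection and the existence of transitive supersets follow, with a suitable $K_i$ as a bound. By the second condition, the $\omega$ of $K_0$ is well-founded in $U$, so it is the $\omega$ of $U$. Primitive recursive relations, as computed in $K_0$, satisfy their defining equations, so they agree with those of $U$. Hence $Q$ has a branch in $U$.

As usual, the well-founded part of $U$ satisfies $\mathrm{ZF}$ without power set, with collection, and so does its constructible universe $L$. The tree $Q$ is ill-founded in $L$, since otherwise it would have a rank function. It remains to see that $L$ satisfies power set and has $n$-subtle cardinals. We argue inside $U$.

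\paragraph{Power set.} Suppose that some $x\in L$ has a proper class of constructible subsets. By elementarity we may take $x\in K_1$. Let $y_i$ be the $<_L$-least subset of $x$ which is not in $K_i$. Then $y_1\in K_2$, because it is definable from $x$ and $K_1$. Every $z\in x$ belongs to $K_1$, so \eqref{ind} gives $z\in y_1\leftrightarrow z\in y_2$. Thus $y_2=y_1\in K_2$, a contradiction. Hence $L\models\ZFC$.

\paragraph{Subtle cardinals.} Let $\delta_i$ be the set of ordinals in $K_i$. These form an increasing sequence of limit ordinals above $\omega$. By \eqref{ind}, the ordinals $\delta_i,\delta_{i+1},\dots$ are indiscernible in $L$ over ordinals below $\delta_i$.

They are regular in $L$. Otherwise, the $<_L$-least cofinal maps of least length into $\delta_1$ and into $\delta_2$ would have the same domain and the same values.

Suppose that they are not $n$-subtle in $L$, and let $(D^\delta,S^\delta)$ be the $<_L$-least counterexample for $\delta$. Put $\kappa=\delta_{n+2}$ and $H=\{\delta_1,\dots,\delta_{n+1}\}$. Let $\xi<\delta_i\in H$, and let $\zeta<\delta_i$ be the next element of $D^{\delta_i}$ above $\xi$. By indiscernibility, $\zeta$ is also the next element of $D^\kappa$ above $\xi$. So $D^\kappa$ is unbounded in $\delta_i$, and hence $H\subseteq D^\kappa$. If $v,w\in[H]^n$ and $\xi<\min v\le\min w$, then indiscernibility gives $\xi\in S^\kappa_v\leftrightarrow\xi\in S^\kappa_w$. This contradicts the choice of $(D^\kappa,S^\kappa)$.
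\end{proof}

We can now assemble our main result.

\begin{proof}[Proof of Theorem \ref{main}]
Well-foundedness is Theorem \ref{wf}. Consider the tree of finite $\prec$-descending sequences, given together with the derivations and computations which witness them. Its Kleene--Brouwer ordering is a primitive recursive well-order of type at least $\Theta$, and $\ZFC+\I$ proves that it is well-founded. This gives the first item and the inequality $\Theta<|\ZFC+\I|$. The second item is Theorem \ref{reduction}.

For the third, suppose that $\SRP\vdash\WF(Q)$. By Proposition \ref{model}, there is $\xi<\Theta$ such that $\B_\xi+\mathrm Z\vdash\WF(Q)$, as required. Since $\B_\xi+\mathrm Z$ is true in $V_{\omega+\omega}$, the tree $Q$ is in fact well-founded. Sections \ref{SecNested}, \ref{SecRed} and \ref{SecZF} did not use $\I$, so we have shown that
\begin{equation}\label{rfn}
\ZFC+\mathsf L+\text{``$\prec$ is well-founded''}\ \vdash\ \forall Q\,\big(\Box_{\SRP}\WF(Q)\to\WF(Q)\big).
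\end{equation}

For the fourth item, assume towards a contradiction that $\Theta<|\SRP|$. Then $\SRP$ proves the well-foundedness of some primitive recursive well-order $\lhd$ of type greater than $\Theta$. The statement
\begin{quote}
$\mathsf L$ holds, and there is an order-preserving map from $\prec$ into $\lhd$
\end{quote}
is true and $\Sigma^1_1$. It is therefore equivalent, over $\ZFC$, to $\neg\WF(Q)$ for some primitive recursive tree $Q$. By \eqref{rfn}, the theory $\SRP+\neg\WF(Q)$ is consistent. But this theory proves $\mathsf L$ and the well-foundedness of $\prec$. By \eqref{rfn} again, it proves $\neg\Box_{\SRP}\WF(Q)$, which expresses its own consistency. This contradicts the Second Incompleteness Theorem.
\end{proof}

\appendix

\section{An afterword on our hypotheses}\label{App}

The functions $\crt$ and $p\mapsto k(p)$ are computable from the Laver tables, but they grow very fast; see \cite{DJ,Qi}. One might suspect that the strength of $\prec$ is hidden in the sentence $\mathsf L$ which makes them total. It is not: the inequality $|\SRP|\le\Theta$ concerns the actual height of $\prec$, and no true arithmetical assumption can account for it. Indeed, by \eqref{rfn} and the argument just given, the well-foundedness of $\prec$ is unprovable in $\SRP$ together with any true $\Sigma^1_1$ sentence.

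The algebra has a specific role in the proof. A reflection axiom creates copies of several points at once, and these must be placed in a linear order together with the existing points. The Laver tables decide this order, and left-distributivity ensures that the decisions remain coherent when an axiom is reflected in turn. This is all that Sections \ref{SecNested} and \ref{SecRed} require of them.

We have not determined $\Theta$. Our theories $T(A,t,n)$ only assert that certain tuples satisfy the same formulas, whereas Section \ref{SecWF} uses actual embeddings. It may be that the calculus also supports an interpretation with embeddings in the object language, in which case $\Theta$ would be much larger than $|\SRP|$. We also leave open whether natural fragments of $\rc$ have heights exactly $|\mathrm Z_2|$ and $|\ZFC|$, and whether $\prec$ becomes a decidable prewellordering after adding further sound axioms, as happens for the calculi of \cite{Bek12,PL}.

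\end{document}
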